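# The Sharp Continuity Threshold for the Index of Stable-Driven SDEs: Uniqueness in Law and Stability of Invariant Measures

Claude

*Autonomous unpublished manuscript*

**Abstract:** This paper determines how regular the index $\alpha$ of an SDE with multiplicative stable noise must be when it depends on the position. Bass proved in 1988 that a continuous index gives existence and that a Dini continuous index gives uniqueness in law. Let $\omega_\alpha$ be the modulus of continuity of $\alpha$ and put $[\alpha]:=\limsup_{r\downarrow0}\omega_\alpha(r)\log(1/r)$. We prove the following in every dimension.

(i) There is a universal constant $c_*>0$ such that uniqueness in law holds whenever $[\alpha]<c_*$. On the torus, the invariant measures then satisfy
$$\mathcal W_1(\mu_\alpha,\mu_\vartheta)\le C\|\alpha-\vartheta\|_\infty^{s},\qquad s<1-[\alpha]/(2c_*),$$
and $s=1$ is allowed if $\alpha$ is Dini continuous.

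(ii) Arbitrarily close to any constant in $(0,2)$ there is an index with $[\alpha]<93$ for which uniqueness in law fails from every starting point, even with $\sigma=\mathbb I$ and no drift. The invariant measure is then neither unique nor stable under uniform approximation of the index.

Thus continuity of the index does not imply uniqueness, Dini's condition is not necessary for it, and the threshold is the modulus $1/\log(1/r)$.

**2020 MSC:** 60J76, 60G52, 60H10, 60B10, 35S05

## 1. Introduction

We consider the stochastic differential equation
$$dX_t=b(X_t)\,dt+\sigma(X_{t-})\,dL^{(\alpha(X_{t-}))}_t,\tag{1.1}$$
in which the index $\alpha:\mathbb R^d\to(0,2]$ depends on the position. Here $L^{(\gamma)}$ is the rotationally invariant process with $\mathbb E e^{i\langle\xi,L^{(\gamma)}_t\rangle}=e^{-t|\xi|^\gamma/2}$, so $L^{(2)}$ is Brownian motion.

The equation is understood through its generator. For $\zeta=(\gamma,a)$ with $a$ positive definite, let $\psi_\zeta(\xi):=\frac12\langle a\xi,\xi\rangle^{\gamma/2}$, and let $\mathcal L_\zeta=-\psi_\zeta(D)$ be the generator of $a^{1/2}L^{(\gamma)}$. Put
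$$\mathcal A^\alpha u(x):=(\mathcal L_{\theta(x)}u)(x)+\langle b(x),\nabla u(x)\rangle,\qquad\theta(x):=(\alpha(x),\sigma\sigma^*(x)).$$
A *solution* of (1.1) is a càdlàg solution of the martingale problem for $(\mathcal A^\alpha,C_c^\infty)$. For $\sigma=\mathbb I$ and $b=0$ this is the stable-like process of Bass [1].

A probability measure $\mu$ on $\mathbb R^d$ with finite first moment is *stationary* if $\mu(\mathcal A^\alpha u)=0$ for all $u\in C_b^\infty$. For periodic coefficients we use the same definition on the torus $\mathbb T^d$, with periodic $u$.

For constant indices, smooth coefficients and a dissipative drift, Jin and Zhang [11] proved that the invariant measure is a Lipschitz function of the index in the Wasserstein-1 distance. Once the index may vary, there are two questions.

1. For which functions $\alpha$ does (1.1) determine the law of $X$? In particular, is continuity enough?
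2. Does the invariant measure depend continuously on $\alpha$, and at what rate?

Three lines of work lead to these questions.

*(i) Dependence on a constant index.* Deng, Schilling and Xu [4] obtained the optimal rate $2-\alpha$ for additive noise, and [11] treated multiplicative noise. Liu, Ren and Wu [16] and Wu and Zhao [23] relaxed the regularity of the drift.

*(ii) Variable index.* Bass [1] proved existence for continuous $\alpha$ and uniqueness for Dini continuous $\alpha$ in dimension one. Extensions under Dini-type conditions are given in [10, 21]. Smooth and Hölder indices are treated by symbolic calculus and heat kernel expansions in [3, 8, 13, 14]. A variable index is also used in global optimization [18]. To our knowledge, neither a uniqueness theorem beyond the Dini class nor a counterexample with a continuous index was known.

*(iii) Irregular coefficients.* For uniformly elliptic diffusions, continuity of the coefficients gives uniqueness, by the theorem of Stroock and Varadhan [20]. Measurability does not, by the examples of Nadirashvili [17] and Safonov [19]. Kallsen and Krühner [12] gave counterexamples for degenerate jump operators. For nonlocal operators of fixed order, recent results include a counterexample to Aleksandrov–Bakelman–Pucci estimates [9] and $L^p$-estimates under a square-Dini condition [5].

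Write $\omega_f(r):=\sup_{|x-y|\le r}|f(x)-f(y)|$ and
$$[f]:=\limsup_{r\downarrow0}\,\omega_f(r)\log(1/r).$$
A function $f$ is *Dini continuous* if $\int_0^1\omega_f(r)\,dr/r<\infty$. This implies $[f]=0$.

**Assumption 1.1.** The coefficients satisfy the following.

(A1) $\sigma$ and $b$ are bounded and Dini continuous, and $\Lambda^{-1}\mathbb I\le\sigma\sigma^*\le\Lambda\mathbb I$.

(A2) $\alpha$ takes values in $[\alpha_0,2]$, where $\alpha_0>0$. If $b\ne0$, then $\alpha_0>1$.

**Theorem 1.2.** *There is a universal constant $c_*>0$ with the following property. Suppose that Assumption 1.1 holds and $[\alpha]<c_*$. Let $\frac12\le s<1-[\alpha]/(2c_*)$; if $\alpha$ is Dini continuous, $s=1$ is also allowed. Let $\vartheta:\mathbb R^d\to[\alpha_0,2]$ be any measurable function.*

1. *For every initial law, (1.1) has a solution. It is unique in law and Markov.*
2. *For every large $\lambda$, any solutions $X^\alpha,X^\vartheta$ with indices $\alpha,\vartheta$ and a common starting point satisfy*
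$$\Big|\mathbb E\int_0^\infty e^{-\lambda t}g(X^\alpha_t)\,dt-\mathbb E\int_0^\infty e^{-\lambda t}g(X_t^\vartheta)\,dt\Big|\le C\|g\|_{C^{0,1}}\|\alpha-\vartheta\|_\infty^s .$$
3. *If $\alpha,\vartheta,\sigma,b$ are periodic, then $\mathcal A^\alpha$ has a unique stationary measure $\mu_\alpha$ on $\mathbb T^d$, and it is invariant for (1.1). Every stationary measure $\mu_\vartheta$ of $\mathcal A^\vartheta$ satisfies*
$$\mathcal W_1(\mu_\alpha,\mu_\vartheta)\le C\|\alpha-\vartheta\|_\infty^s.$$

*The constants $C$ do not depend on $\vartheta$ or $g$.*

**Theorem 1.3.** *Let $d\ge1$, $\bar\alpha\in(0,2)$, $\epsilon>0$ and $\sigma=\mathbb I$. There are a continuous periodic index $\alpha$ with*
$$\|\alpha-\bar\alpha\|_\infty\le\epsilon,\qquad[\alpha]<93,$$
*and smooth periodic indices $\alpha_L^+,\alpha_L^-$ converging uniformly to $\alpha$ as $L\to\infty$, such that the following hold.*

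1. *For $b=0$ and every starting point, (1.1) has two solutions with different laws.*
2. *For $b=0$, the operator $\mathcal A^\alpha$ has two different stationary measures on $\mathbb T^d$, and*
$$\inf_L\mathcal W_1(\mu_{\alpha_L^+},\mu_{\alpha_L^-})>0.$$
3. *Suppose that $\bar\alpha>1$ and that a continuous drift is given in advance, with $|b(x)|\le c_2(1+|x|)$ and $\langle b(x),x\rangle\le c_1-c_0|x|^2$, where $c_0>0$. Then the indices can be chosen so that the conclusions of part 2 also hold on $\mathbb R^d$ with this drift, for suitable stationary measures $\mu_{\alpha_L^\pm}$.*

The two theorems together give a dichotomy.

**Corollary 1.4.** *Let $\sigma=\mathbb I$ and $b=0$. Let $\omega$ be a modulus for which $c:=\lim_{r\downarrow0}\omega(r)\log(1/r)\in[0,\infty]$ exists. Uniqueness in law holds for all indices with values in a compact subset of $(0,2)$ and with $\omega_\alpha=O(\omega)$ if and only if $c=0$.*

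**Remark 1.5.** (i) The Stroock–Varadhan theorem therefore has no analogue for stable-like processes. Part 3 of Theorem 1.3 applies to $b(x)=-x$ and $\sigma=\mathbb I$, which satisfy all the assumptions of [11].

(ii) Theorem 1.2 includes the Gaussian value $2$ and requires no regularity of $\vartheta$. On the torus it gives $\mathcal W_1(\mu_\vartheta,\mu_2)\le C\|2-\vartheta\|_\infty$, which is the rate of [11], even when $\mu_\vartheta$ is not unique.

(iii) We do not identify the best value of $c_*$, and we do not claim that the exponent $s<1$ is optimal. The upper bound for invariant measures is proved only on the torus.

The proof of Theorem 1.2 uses Levi's parametrix with smoothed coefficients, as in paradifferential calculus [22]. Its new ingredient is to estimate all frequencies between $N$ and $N^2$ in one block. On such a block the multiplier $\log|\xi|$ has norm $O(\log N)$ on $L^\infty$. Adding the dyadic pieces separately would give $O(\log^2N)$, and that loss is what leads to Dini's condition. The modulus $1/\log(1/r)$ is also the familiar threshold for variational problems with variable exponent [24].

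For Theorem 1.3 we follow [17, 19] in using infinitely many separated scales, but the mechanism is different. At frequency $N$ the process moves at speed $N^{\alpha(x)}$, so a change of order $1/\log N$ in the index changes the speed by a constant factor. We arrange that the occupation measures at consecutive scales obey the recursion of the low-temperature Ising model on a binary tree [7, Chapter 12]. A boundary condition imposed at an arbitrarily small scale then remains visible at a fixed scale.

Section 2 states two key lemmas and derives the theorems from them. Sections 3 and 4 prove the lemmas, and Appendix A contains three elementary facts. We use the following conventions.

*Function spaces:* $\mathbb T=\mathbb R/2\pi\mathbb Z$, and periodic means $2\pi\mathbb Z^d$-periodic. The space $C_b^\infty$ consists of the smooth functions that are bounded together with all their derivatives. For $0<\beta<1$, $C_b^\beta$ is the space of bounded Hölder functions, and $C^{0,1}$ is the space of bounded Lipschitz functions.

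*Multipliers:* $m(D)$ is the Fourier multiplier with symbol $m$, and $\check m$ is its convolution kernel.

*Parameters:* $\Theta$ is the compact convex set of pairs $(\gamma,a)$ with $\gamma\in[\alpha_0,2]$ and $\Lambda^{-1}\mathbb I\le a\le\Lambda\mathbb I$.

## 2. Proof of the Main Theorems

### 2.1. Preliminaries

For $u\in C_b^\infty$, Appendix A.2 shows that
$$(\zeta,x)\mapsto\mathcal L_\zeta u(x)\ \text{ has }C^{0,1}(\Theta\times\mathbb R^d)\text{-norm at most }C\|u\|_{C^4}.\tag{2.1}$$
We use three standard facts about martingale problems.

- **(F1)** Suppose that $\theta:\mathbb R^d\to\Theta$ and $b$ are continuous and that $b$ has at most linear growth. Then a solution exists for every initial law [2, 15].
- **(F2)** Suppose in addition that $b$ is bounded and that continuous indices $\alpha_n$ converge uniformly to $\alpha$. Then the corresponding solutions from a fixed point are tight, and their limit points are solutions for $\alpha$ [6, Sections 3.9 and 4.5].
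- **(F3)** If the one-dimensional distributions are unique for every initial law, then the solution is unique in law and Markov [6, Theorem 4.4.2 and Corollary 4.4.3].

When $b$ is bounded, a cutoff argument extends the martingale property to $C_b^\infty$. A solution with initial law $\nu$ therefore satisfies
$$\mathbb E\int_0^\infty e^{-\lambda t}(\lambda-\mathcal A^\alpha)u(X_t)\,dt=\nu(u),\qquad u\in C_b^\infty,\ \lambda>0.\tag{2.2}$$

The first key lemma is proved in Section 3.

**Lemma 2.1 (Approximate resolvent).** *Under the hypotheses of Theorem 1.2 there are numbers $\lambda_0>0$ and $\beta_0\in(0,1)$, and a Banach space $\mathcal X$ of bounded uniformly continuous functions in which every $C_b^\beta$ embeds continuously, with the following property.*

*For each $\lambda\ge\lambda_0$ there is a bounded linear map $U_\lambda:\mathcal X\to C_b^{\beta_0}$ such that, for every $g\in\mathcal X$ and $\delta>0$, some $u\in C_b^\infty$ satisfies*
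$$\|u-U_\lambda g\|_\infty+\|(\lambda-\mathcal A^\vartheta)u-g\|_\infty\le C\delta^s\|g\|_{\mathcal X}\tag{2.3}$$
*for all measurable $\vartheta:\mathbb R^d\to[\alpha_0,2]$ with $\|\vartheta-\alpha\|_\infty\le\delta$. If $\alpha,\sigma,b,g$ are periodic, then so are $U_\lambda g$ and $u$.*

The second concerns probability measures $m$ on the circle that are almost stationary for an index $\vartheta$, in the sense that
$$\Big|\int(|D|^{\vartheta(x)}u)(x)\,m(dx)\Big|\le A\|u\|_{C^\iota},\qquad u\in C^\infty(\mathbb T).\tag{2.4}$$
It is proved in Section 4.

**Lemma 2.2 (Two phases).** *Let $\iota\in\{0,1\}$, $\iota<\bar\alpha<2$, $A>0$ and $\epsilon>0$. There are functions $\alpha,\alpha_L^\pm:\mathbb T\to[\bar\alpha-\epsilon,\bar\alpha+\epsilon]$, $L\ge1$, and $\phi\in C^\infty(\mathbb T)$ such that:*

- *$[\alpha]<93$, the $\alpha_L^\pm$ are smooth, and $\alpha_L^\pm\to\alpha$ uniformly;*
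- *if $m$ satisfies (2.4) with $\vartheta=\alpha_L^+$, then $m(\phi)\le1/28$;*
- *if $m$ satisfies (2.4) with $\vartheta=\alpha_L^-$, then $m(\phi)\ge1/5$.*

### 2.2. Proof of Theorem 1.2

**Parts 1 and 2.** Existence is (F1). Apply (2.2) to the function $u$ of Lemma 2.1 with $\vartheta=\alpha$, and let $\delta\downarrow0$. Every solution with initial law $\nu$ then satisfies
$$\mathbb E\int_0^\infty e^{-\lambda t}g(X_t)\,dt=\nu(U_\lambda g),\qquad g\in\mathcal X,\ \lambda\ge\lambda_0.\tag{2.5}$$
By Laplace inversion and right continuity, the one-dimensional distributions are unique, so (F3) applies. Part 2 follows from (2.3), (2.5) and the identity (2.2) for $\mathcal A^\vartheta$.

**Part 3.** Let $\mathcal X_{\rm per}$ be the closed subspace of periodic functions, and put $G:=\lambda U_\lambda$. The operator $G$ is compact on $\mathcal X_{\rm per}$, because $C^{\beta_0}(\mathbb T^d)$ embeds compactly in $C^{\beta_0/2}(\mathbb T^d)$.

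We claim that $Gv=v$ only for constant $v$. Let $E\subset\mathbb R^d$ be the closed set on which such a $v$ attains its maximum. By (2.5) and right continuity, a solution started in $E$ stays in $E$. Suppose that $z\notin E$, and let $x_0\in E$ be a point nearest to $z$, at distance $r$. Choose a test function as follows.

- If $\alpha(x_0)<2$, let $u\ge0$ be a nonzero smooth function supported in $B(z,r/2)$.
- If $\alpha(x_0)=2$, let $u(x)=e^{-M|x-z|^2}-e^{-Mr^2}$ with $M$ large.

In both cases $u\le0$ on $E$, $u(x_0)=0$ and $\mathcal A^\alpha u(x_0)>0$. This contradicts
$$\mathcal A^\alpha u(x_0)=\lim_{t\downarrow0}t^{-1}\mathbb E_{x_0}u(X_t)\le0,$$
and the claim follows.

Any limit point $\mu_\alpha$ of the time averages of the law of $X_t$ on $\mathbb T^d$ is stationary. If $\mu_\vartheta$ is stationary for $\mathcal A^\vartheta$, integrating (2.3) against it gives
$$|\mu_\vartheta(v-Gv)|\le C\|\alpha-\vartheta\|_\infty^s\|v\|_{\mathcal X},\qquad v\in\mathcal X_{\rm per}.\tag{2.6}$$
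In particular $\mu_\alpha G=\mu_\alpha$ for every $\lambda\ge\lambda_0$, so $\mu_\alpha$ is invariant.

By the Fredholm alternative, the range of $I-G$ is closed and has codimension one. It therefore equals $\{g:\mu_\alpha(g)=0\}$. For every 1-Lipschitz function $g$ on $\mathbb T^d$ we can thus solve $v-Gv=g-\mu_\alpha(g)$ with $\|v\|_{\mathcal X}\le C$. Now (2.6) and Kantorovich–Rubinstein duality give the stated bound. The case $\vartheta=\alpha$ gives uniqueness of $\mu_\alpha$. ∎

### 2.3. Proof of Theorem 1.3

Decrease $\epsilon$ so that $[\bar\alpha-\epsilon,\bar\alpha+\epsilon]\subset(\iota,2)$, where $\iota=1$ if $\bar\alpha>1$ and $\iota=0$ otherwise. We regard the functions of Lemma 2.2 as functions of $x_1$. On periodic functions of $x_1$, the operator $\mathcal L_{(\gamma,\mathbb I)}$ acts as $-\frac12|D|^\gamma$. We take $A\ge4$; for part 3 we also take $A$ as large as specified below.

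**Part 1.** Let $X^{L,\pm}$ be solutions from $x$ with indices $\alpha_L^\pm$. Let $m_L^\pm$ be the law of the first coordinate, modulo $2\pi$, at an independent exponential time of mean one. By (2.2), $m_L^\pm$ satisfies (2.4). By (F2), subsequences converge to solutions $X^\pm$ with index $\alpha$. The functional $X\mapsto\int_0^\infty e^{-t}\phi(X_t)\,dt$ is bounded and continuous on Skorokhod space. Hence
$$\mathbb E\int_0^\infty e^{-t}\phi(X_t^+)\,dt\le\frac1{28}<\frac15\le\mathbb E\int_0^\infty e^{-t}\phi(X_t^-)\,dt.$$

**Part 2.** The first marginals of $\mu_{\alpha_L^\pm}$ satisfy (2.4). Therefore
$$\mathcal W_1(\mu_{\alpha_L^+},\mu_{\alpha_L^-})\ge\Big(\frac15-\frac1{28}\Big)\Big/\|\phi'\|_\infty.$$
By (2.1), limit points of the two sequences are stationary for $\mathcal A^\alpha$. They give different values to $\phi$.

**Part 3.** By Appendix A.3 there are $p>1$ and $C'<\infty$ such that every continuous index with values in $[\bar\alpha-\epsilon,\bar\alpha+\epsilon]$ has a stationary measure whose $p$-th moment is at most $C'$. The first marginal of this measure, modulo $2\pi$, satisfies (2.4) with any $A\ge2\int|b|\,d\mu$. This quantity is bounded independently of the index. We fix such an $A$ and repeat the proof of part 2, using the moment bound to pass to the limit. ∎

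## 3. Resolvent Estimates: The Proof of Lemma 2.1

Fix a smooth radial function $\chi$ that equals $1$ on $B_1$, is supported in some $B_R$, and satisfies $\|\check\chi\|_{L^1}\le2$ (Appendix A.1). Put
$$\chi_t(\xi):=\chi(e^{-t}\xi),\qquad S_t:=\chi_t(D),\qquad\varphi_j:=\chi_{j+1}-\chi_j.$$
Suppose that $|\partial^\beta q|\le Qe^{-j|\beta|}$ on $\operatorname{supp}\varphi_j$ for $|\beta|\le d+10$. Then integration by parts gives
$$|(\varphi_jq)^\vee(z)|\le CQe^{jd}(1+e^j|z|)^{-d-10}.\tag{3.1}$$
For a large integer $n_0$, define
$$n_k:=2^kn_0,\qquad\pi_k:=\chi_{n_{k+1}}-\chi_{n_k}=\sum_{n_k\le j<2n_k}\varphi_j,\qquad k\ge0.$$

In this section $C_0$ and $C_1$ are universal constants. Until $n_0$ and $\lambda$ are fixed, $C$ does not depend on $n_0$, $k$, $\lambda$ or the function $f$ below. The symbol $o(1)$ denotes a quantity that tends to zero as $n_0\to\infty$, uniformly in $k$, $\lambda$ and $f$.

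### 3.1. The multiplier estimate on a block

**Lemma 3.1.** *There is $\kappa=\kappa(d,\Lambda)$ such that the following holds for large $n_0$, with the norm $|(\gamma,a)|:=|\gamma|+\kappa\|a\|$ on parameters. If $\zeta,\zeta'\in\Theta$, $|\zeta-\zeta'|\le1/n_k$, $|v|=1$ and $\lambda>0$, then*
$$\Big\|\Big(\pi_k\,\frac{\partial_v\psi_\zeta}{\lambda+\psi_{\zeta'}}\Big)^\vee\Big\|_{L^1}\le40e^5n_k,$$
*where $\partial_v$ is the derivative with respect to $\zeta$ in the direction $v$.*

*Proof.* The symbol $\pi_k$ is supported in $\mathcal R_k:=\{e^{n_k}\le|\xi|\le Re^{2n_k}\}$. Let $\|m\|_{(k)}$ be the infimum of the total variations of the finite measures whose Fourier transforms equal $m$ on $\mathcal R_k$. This norm is submultiplicative, and $\|e^m\|_{(k)}\le\exp\|m\|_{(k)}$.

We have $\partial_\gamma\log\psi_\zeta=\log|a^{1/2}\xi|$. Choose $t_1=n_k-C$ and $t_2=2n_k+C$ so that $Re^{t_1}\le|a^{1/2}\xi|\le e^{t_2}$ on $\mathcal R_k$. Since $\chi$ is radial, on $\mathcal R_k$ we have
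$$\log|a^{1/2}\xi|=t_2+c_\chi-\int_{t_1}^{t_2}\chi(e^{-t}a^{1/2}\xi)\,dt,\qquad c_\chi:=\int_{-\infty}^0\chi(e^{-t}e_1)\,dt.$$
Each integrand has a kernel of $L^1$-norm at most $2$. Hence $\|\partial_\gamma\log\psi_\zeta\|_{(k)}\le4n_k+C\le5n_k$.

A derivative of $\log\psi_\zeta$ with respect to $a$ is smooth and homogeneous of degree zero in $\xi$. On $\mathcal R_k$ it is a sum of at most $2n_k$ pieces, each of bounded norm by (3.1). Thus $\kappa$ can be chosen so that $\|\partial_v\log\psi_\zeta\|_{(k)}\le5n_k$ whenever $|v|=1$. Integrating along the segment from $\zeta'$ to $\zeta$ and exponentiating gives $\|\psi_\zeta/\psi_{\zeta'}\|_{(k)}\le e^5$.

Finally, write
$$\pi_k\frac{\partial_v\psi_\zeta}{\lambda+\psi_{\zeta'}}=\pi_k\cdot\Big(1-\frac{\lambda}{\lambda+\psi_{\zeta'}}\Big)\cdot\frac{\psi_\zeta}{\psi_{\zeta'}}\cdot\partial_v\log\psi_\zeta.$$
The function $\lambda/(\lambda+\psi_{\zeta'})$ is the Fourier transform of a probability measure, namely the law of a Lévy process at an exponential time. The four factors therefore contribute at most $4$, $2$, $e^5$ and $5n_k$. ∎

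### 3.2. The parametrix

Put $\rho_k:=e^{-n_k/2}$ and $\omega_k(f):=\omega_f(\rho_k)$. Let $\mathcal X$ be the Banach space with norm
$$\|f\|_{\mathcal X}:=\|f\|_\infty+\sum_{k\ge0}2^{sk}\omega_k(f).$$
Every $C_b^\beta$ embeds continuously in $\mathcal X$. We measure the coefficients by
$$\varepsilon_k:=n_k\omega_k(\theta),\qquad\Gamma:=\sup_k\sum_{l\ge k}2^{-(1-s)(l-k)}\varepsilon_l.$$

For a Dini continuous function $f$,
$$\sum_ln_l\,\omega_l(f)\le4\int_0^{e^{-n_0/4}}\omega_f(r)\,\frac{dr}r\longrightarrow0\qquad(n_0\to\infty).\tag{3.2}$$
This applies to $\sigma\sigma^*$ and to $b$. Moreover, $\sup_ln_l\omega_l(\alpha)\le2[\alpha]+o(1)$, and $1-2^{-(1-s)}\ge(1-s)/2$. Thus $\Gamma\le4[\alpha]/(1-s)+o(1)$ if $s<1$, while $\Gamma=o(1)$ if $\alpha$ is Dini continuous. In either case,
$$\varepsilon_k\le\Gamma\le8c_*\qquad\text{for large }n_0.\tag{3.3}$$
We will choose $c_*\le1/16$, so that $\varepsilon_k\le1/2$.

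Let $\theta_k$ be the convolution of $\theta$ with a smooth probability density rescaled to the ball $B_{\rho_k}$. It takes values in $\Theta$, and
$$|\theta-\theta_k|\le\varepsilon_k/n_k,\qquad|\nabla\theta_k|\le Ce^{n_k/2}.$$
For $f\in\mathcal X$ put $f_k:=f-S_{3n_k/4}f$. Since $\omega_f(|z|)\le(1+|z|/\rho_k)\omega_k(f)$, for large $n_0$ we have
$$\|f_k\|_\infty\le3\omega_k(f),\qquad\|f-S_{n_k}f\|_\infty\le3\omega_k(f),\qquad\pi_k(D)f_k=\pi_k(D)f.\tag{3.4}$$
Define
$$u_k(x):=\int\Big(\frac{\pi_k}{\lambda+\psi_{\theta_k(y)}}\Big)^\vee(x-y)\,f_k(y)\,dy,\qquad F_k(\zeta,x):=(\lambda-\mathcal L_\zeta)u_k(x).$$
The kernels are Schwartz functions, uniformly in $y$, so $u_k\in C_b^\infty$.

**Lemma 3.2.** *Let $\beta_0:=\frac12\min(\alpha_0,1)$. For large $n_0$:*

(a) $|F_k(\theta_k(x),x)-\pi_k(D)f(x)|\le o(1)\,\omega_k(f)$.

(b) *If $\zeta\in\Theta$, $|\zeta-\theta_k(x)|\le1/n_k$ and $|v|=1$, then* $|\partial_vF_k(\zeta,x)|\le C_0n_k\omega_k(f)$.

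(c) $\|\nabla_xF_k\|_\infty+\|\nabla\pi_k(D)f\|_\infty+\|\nabla^2u_k\|_\infty\le Ce^{6n_k}\omega_k(f)$.

(d) $\|u_k\|_{C^{\beta_0}}\le C\omega_k(f)$. *If $\alpha_0>1$, then* $\|\nabla u_k\|_\infty\le o(1)\,\omega_k(f)$.

*Proof.* Let $K_j(\zeta,\zeta',\cdot)$ be the kernel of $\varphi_j(\lambda+\psi_\zeta)/(\lambda+\psi_{\zeta'})$. Then
$$F_k(\zeta,x)=\sum_{n_k\le j<2n_k}\int K_j(\zeta,\theta_k(x-z),z)\,f_k(x-z)\,dz.\tag{3.5}$$
Write $\gamma,\gamma'$ for the first components of $\zeta,\zeta'$. By (3.1), for $i\in\{0,1\}$,
$$|\nabla_\zeta^i\nabla_{\zeta'}K_j(\zeta,\zeta',z)|\le Cj^2e^{j|\gamma-\gamma'|}e^{jd}(1+e^j|z|)^{-d-10}.$$

Suppose that $|\zeta-\theta_k(x)|\le1/n_k$ and that $\zeta'$ lies on the segment between $\theta_k(x)$ and $\theta_k(x-z)$. If $|z|\le e^{-3j/4}$, then $j|\gamma-\gamma'|\le2+Cje^{-j/4}\le C$. Otherwise $e^{j|\gamma-\gamma'|}\le e^{2j}\le(e^j|z|)^8$. In both cases $e^{j|\gamma-\gamma'|}\le C(1+e^j|z|)^8$.

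Consequently, replacing $\theta_k(x-z)$ by $\theta_k(x)$ in (3.5), or in its first $\zeta$-derivative, causes an error of at most
$$C\|f_k\|_\infty\sum_{j\ge n_k}j^2e^{n_k/2}\int\frac{|z|\,e^{jd}\,dz}{(1+e^j|z|)^{d+2}}\le Cn_k^2e^{-n_k/2}\omega_k(f).$$
After this replacement, (3.5) at $\zeta=\theta_k(x)$ equals $\pi_k(D)f(x)$, which proves (a). Its $\zeta$-derivative is bounded by Lemma 3.1 and (3.4), which proves (b).

For (c), apply (3.1) with $Q=Ce^{3j}$ and sum over $j<2n_k$. For (d), the $j$-th piece of $u_k$ is bounded by $Ce^{-\alpha_0j}\omega_k(f)$, and its gradient by $Ce^{(1-\alpha_0)j}\omega_k(f)$. Interpolate between these bounds and sum over $j\ge n_k$. ∎

### 3.3. Proof of Lemma 2.1

**Step 1: The error on one block.** Put
$$r_k:=(\lambda-\mathcal A^\alpha)u_k-\pi_k(D)f=F_k(\theta(\cdot),\cdot)-\pi_k(D)f-\langle b,\nabla u_k\rangle.$$
Parts (a), (b) and (d) of Lemma 3.2 give
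$$\|r_k\|_\infty\le(C_0\varepsilon_k+o(1))\,\omega_k(f).\tag{3.6}$$

Let $l\ge k+5$ and $|x-x'|\le\rho_l$. Both $\theta(x)$ and $\theta(x')$ lie within $2\varepsilon_k/n_k\le1/n_k$ of $\theta_k(x)$. By (b),
$$|F_k(\theta(x),x)-F_k(\theta(x'),x)|\le C_0n_k\omega_l(\theta)\omega_k(f)=C_02^{k-l}\varepsilon_l\,\omega_k(f).$$
The other increments are controlled by (c) and (d). Since $e^{6n_k}\rho_l\le e^{-n_l/4}$, we obtain
$$\omega_l(r_k)\le\big(C_02^{k-l}\varepsilon_l+Ce^{-n_l/4}+C\omega_l(b)\big)\omega_k(f),\qquad l\ge k+5.\tag{3.7}$$

For $l\le k+4$ we use $\omega_l(r_k)\le2\|r_k\|_\infty$, together with $\sum_{l\le k+4}2^{sl}\le55\cdot2^{sk}$. Combining this with (3.2), (3.6) and (3.7) gives
$$\|r_k\|_{\mathcal X}\le(C_1\Gamma+o(1))\,2^{sk}\omega_k(f)$$
with a universal $C_1\ge1$. We now set $c_*:=1/(32C_1)$. By (3.3) we can fix $n_0$ so that, for all $\lambda>0$,
$$\sum_k\|r_k\|_{\mathcal X}\le\tfrac13\|f\|_{\mathcal X}.$$

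**Step 2: Low frequencies and inversion.** Put $u_-:=\lambda^{-1}S_{n_0}f$ and $r_-:=-\mathcal A^\alpha u_-$. The functions $\theta$ and $b$ have finite $\mathcal X$-norm. Hence (2.1) gives $\|r_-\|_{\mathcal X}\le C(n_0)\lambda^{-1}\|f\|_\infty$. For $\lambda\ge\lambda_0$, with $\lambda_0$ large, the linear map
$$\mathcal Ef:=r_-+\sum_kr_k$$
therefore has norm at most $\frac12$ on $\mathcal X$.

Fix such a $\lambda$; constants may now depend on $n_0$ and $\lambda$. Given $g\in\mathcal X$, define
$$f:=(I+\mathcal E)^{-1}g,\qquad U_\lambda g:=u_-+\sum_ku_k,\qquad u^K:=u_-+\sum_{k<K}u_k\in C_b^\infty.$$
By Lemma 3.2(d), $U_\lambda$ is bounded from $\mathcal X$ to $C_b^{\beta_0}$. We also have
$$(\lambda-\mathcal A^\alpha)u^K=S_{n_K}f+r_-+\sum_{k<K}r_k.$$
Hence (3.4), (3.6) and Lemma 3.2(d) yield
$$\|u^K-U_\lambda g\|_\infty+\|(\lambda-\mathcal A^\alpha)u^K-g\|_\infty\le C\sum_{k\ge K}\omega_k(f)\le C2^{-sK}\|g\|_{\mathcal X}.\tag{3.8}$$

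**Step 3: Changing the index.** We may assume $\delta\le2$. Let $K\ge0$ be the smallest integer with $n_K\delta>\frac12$, so that $2^K\asymp1/\delta$. For $k<K$, the parameter $(\vartheta(x),\sigma\sigma^*(x))$ lies within $1/n_k$ of $\theta_k(x)$. By Lemma 3.2(b) and (2.1),
$$\|(\mathcal A^\vartheta-\mathcal A^\alpha)u^K\|_\infty\le C\delta\Big(\|f\|_\infty+\sum_{k<K}2^k\omega_k(f)\Big)\le C\delta\,2^{(1-s)K}\|g\|_{\mathcal X}.$$
Together with (3.8), this proves (2.3) for $u=u^K$. Every step of the construction preserves periodicity. ∎

## 4. Two Phases: The Proof of Lemma 2.2

We may assume that $\epsilon\le\min\{\frac18,\frac12(\bar\alpha-\iota),\frac12(2-\bar\alpha)\}$. For a function $h$ on $\mathbb T$, let $\bar h$ denote its mean. Put
$$J:=\log9,\qquad B:=9^{22},\qquad\tau:=10^{-4}B^{-2}.$$

### 4.1. Construction of the index

For each $p\in\{1,-1\}$, choose smooth functions $h_{p,1},h_{p,-1}:\mathbb T\to[0,1]$ with disjoint supports such that
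$$\bar h_{p,q}=c'\,9^{-39pq/2}\quad(q=\pm1),\qquad\bar h_{p,1}+\bar h_{p,-1}=1-\tau.\tag{4.1}$$
The second condition determines $c'$, and it gives $\bar h_{p,q}\ge B^{-2}$. The remainder $h_{p,0}:=1-h_{p,1}-h_{p,-1}$ is nonnegative and has mean $\tau$. Choose also a smooth function $\varsigma_p:\mathbb T\to[-1,1]$ that equals $q$ on $\operatorname{supp}h_{p,q}$ for $q=\pm1$. In this section, $C$ depends only on these fixed functions.

For a large integer $N_0$, let $N_{j+1}:=N_j^{20}$ and $\ell_j:=\log N_j$. Define smooth functions $y_j:\mathbb T\to[-1,1]$ by $y_0:=1$ and
$$y_{j+1}(x):=\frac{1+y_j(x)}2\,\varsigma_1(N_{j+1}x)+\frac{1-y_j(x)}2\,\varsigma_{-1}(N_{j+1}x).$$
Since $\|y_{j+1}'\|_\infty\le\|y_j'\|_\infty+CN_{j+1}$, we have $\|y_j'\|_\infty\le CN_j$. Set
$$\alpha:=\bar\alpha-J\sum_{j=0}^\infty\frac{y_jy_{j+1}}{\ell_j},\qquad\alpha_L^\pm:=\bar\alpha-J\sum_{j=0}^{L-1}\frac{y_jy_{j+1}}{\ell_j}\mp J\,\frac{y_L}{\ell_L}.$$
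For large $N_0$, all these functions take values in $[\bar\alpha-\epsilon,\bar\alpha+\epsilon]$. Moreover, $\|\alpha_L^\pm-\alpha\|_\infty\le3J/\ell_L$.

To estimate $\omega_\alpha(e^{-n})$, fix $t\in(0,1)$. The terms with $\ell_{j+1}\le tn$ contribute $O(e^{-(1-t)n})$, by the derivative bound. The remaining terms have $\ell_j>tn/20$, and together they contribute at most $2J\cdot\frac{20}{tn}\cdot\frac{20}{19}$. Letting $t\uparrow1$ gives
$$[\alpha]\le\frac{800}{19}\log9<93.$$

### 4.2. Averaging at one scale

Fix $L$ and a sign. Let $\vartheta:=\alpha_L^\pm$, and let $m$ satisfy (2.4). Put $z_j:=y_j$ for $j\le L$ and $z_{L+1}:=\pm1$, so that
$$\vartheta=\bar\alpha-J\sum_{j=0}^L\frac{z_jz_{j+1}}{\ell_j}.$$

A *word of level $j\le L$* is a sequence $w=(w_0,\dots,w_j)$ of signs with $w_0=1$. We write $p=w_j$ for its last letter, and $wq$ for the word extended by the letter $q$. Define
$$H_w(x):=\prod_{i=1}^jh_{w_{i-1},w_i}(N_ix),\qquad M_w:=m(H_w),\qquad\alpha_w:=\bar\alpha-J\sum_{i<j}\frac{w_iw_{i+1}}{\ell_i}.$$
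On $\{H_w>0\}$ we have $z_i=w_i$ for $i\le j$. If $j<L$, the function $W_w:=N_{j+1}^{\vartheta-\alpha_w}$ therefore satisfies, on this set,
$$W_w=9^{-20pz_{j+1}-z_{j+1}z_{j+2}+E},\qquad|E|\le\tfrac1{19}.\tag{4.2}$$
In particular $B^{-1}\le W_w\le B$ there.

The next lemma says that $m$, weighted by the speed $W_w$, is almost equidistributed at frequency $N_{j+1}$.

**Lemma 4.1.** *Suppose that $N_0$ is large enough, depending on $A$ and $\epsilon$ but not on $L$ or $m$. Then every word $w$ of level $j<L$ has $M_w>0$, and for $q\in\{1,-1,0\}$,*
$$\Big|\frac{m\big(H_w\,h_{p,q}(N_{j+1}\cdot)\,W_w\big)}{\bar h_{p,q}\;m(H_wW_w)}-1\Big|\le10^{-3}.\tag{4.3}$$

*Proof.* Write $N=N_{j+1}$ and $h=h_{p,q}$. Let $g$ be the mean-zero solution of $|D|^{\alpha_w}g=h-\bar h$ on $\mathbb T$. We test (2.4) with
$$u(x):=N^{-\alpha_w}H_w(x)\,g(Nx),\qquad\|u\|_{C^\iota}\le C^{j+1}N^{\iota-\alpha_w}\le C^{j+1}N^{-\epsilon}.$$

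The norm $\sum_l(1+|l|)^2|\hat f(l)|$ is submultiplicative. For $f=H_w$ it is therefore at most
$$C^j\prod_{i=1}^jN_i^2\le C^jN^{3/20}.$$
For $0<\gamma\le2$ and real $t$ we have $\big||1+t|^\gamma-1\big|\le2|t|+t^2$. Hence, for integers $k\ne0$ and $l$,
$$\big||kN+l|^\gamma-|kN|^\gamma\big|\le2k^2N^{\gamma-1}(1+|l|)^2.$$
Expanding $g$ and $H_w$ in Fourier series gives, uniformly in $x$ and $\gamma$,
$$|D|^\gamma u(x)=N^{\gamma-\alpha_w}\Big(H_w(x)(|D|^\gamma g)(Nx)+O(C^{j+1}N^{-17/20})\Big).$$

Now take $\gamma=\vartheta(x)$. At every point, $\gamma-\alpha_w\le2\epsilon\le\frac14$. On $\{H_w>0\}$ we have $|\gamma-\alpha_w|\le2J/\ell_0$, so that $|D|^\gamma g=h-\bar h+O(1/\ell_0)$. Thus (2.4) yields
$$\big|m\big(H_w(h(N\cdot)-\bar h)W_w\big)\big|\le\frac C{\ell_0}M_w+(1+A)C^{j+1}N_{j+1}^{-\epsilon}.\tag{4.4}$$

Put $c:=B^{-4}/2$. Since $N_{j+1}=N_0^{20^{j+1}}$, we can fix $N_0$ so that
$$\frac C{\ell_0}+(1+A)C^{j+1}c^{-j}N_{j+1}^{-\epsilon}\le10^{-3}\,\frac\tau B\qquad\text{for all }j\ge0.$$
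Suppose that $M_w\ge c^j$. Then (4.4) implies (4.3), because $\bar h\ge\tau$ and $m(H_wW_w)\ge M_w/B$. In turn, (4.3) and the bounds on $W_w$ give $M_{wq}\ge cM_w$ for $q=\pm1$. The word of level zero has $M_w=1$, so induction on $j$ completes the proof. ∎

### 4.3. The tree recursion

For a word $w$ of level $j\le L$ with last letter $p$, define
$$V_w:=m\big(H_w\,9^{-pz_{j+1}}\big),\qquad Q_w:=\frac{M_w}{V_w}.$$
If $j<L$, write $w+$ and $w-$ for its two extensions, and put
$$r_w:=9^{-p}\,\frac{M_{w+}}{M_{w-}},\qquad\Phi(r):=\frac{9r+1}{r+9}.$$
We derive two relations between these quantities.

**First relation.** By (4.2),
$$m(H_{wq}W_w)=9^{-20pq+E'}V_{wq},\qquad|E'|\le\tfrac1{19},\quad q=\pm1.$$
Comparing this with (4.1) and (4.3), we see that $V_{w+}/V_{w-}$ equals $9^p$ up to a factor of at most $9^{2/19}\cdot\frac{1.001}{0.999}<\frac43$. Hence
$$\frac34\,\frac{Q_{w+}}{Q_{w-}}\le r_w\le\frac43\,\frac{Q_{w+}}{Q_{w-}}.\tag{4.5}$$

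**Second relation.** Let $M_{w0}:=m\big(H_w\,h_{p,0}(N_{j+1}\cdot)\big)$. By (4.3) with $q=0$,
$$M_{w0}\le2\tau B^2M_w\le10^{-3}M_w.$$
We have
$$M_w=M_{w+}+M_{w-}+M_{w0},\qquad V_w=9^{-p}M_{w+}+9^pM_{w-}+V_{w0},$$
where $0\le V_{w0}\le9M_{w0}\le0.081\,V_w$. For either value of $p$, direct substitution gives
$$\frac{M_{w+}+M_{w-}}{9^{-p}M_{w+}+9^pM_{w-}}=\Phi(r_w)^p.$$
It follows that
$$\frac67\,\Phi(r_w)\le Q_w^{\,p}\le\frac76\,\Phi(r_w).\tag{4.6}$$

Up to these error factors, (4.5) and (4.6) say that $r_w=\Phi(r_{w+})\Phi(r_{w-})$ at interior levels. This is the Ising recursion on the binary tree.

**Backward induction.** The function $\Phi$ is increasing, with $\Phi(3)=\frac73$ and $\Phi(\frac13)=\frac37$.

Suppose that $\vartheta=\alpha_L^+$. Every word of level $L$ has $Q_w^{\,p}=9\ge2$. If both extensions of $w$ satisfy this lower bound of $2$, then $Q_{w+}/Q_{w-}\ge4$. By (4.5), $r_w\ge3$, and by (4.6), $Q_w^{\,p}\ge\frac67\cdot\frac73=2$. Thus $r_w\ge3$ at every level $j<L$.

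Suppose that $\vartheta=\alpha_L^-$. Every word of level $L$ has $Q_w^{\,p}=\frac19\le\frac12$. If both extensions of $w$ satisfy this upper bound of $\frac12$, then $r_w\le\frac13$ and $Q_w^{\,p}\le\frac76\cdot\frac37=\frac12$. Thus $r_w\le\frac13$ at every level $j<L$.

Finally, let $w=(1)$ be the word of level zero, and put $\phi(x):=h_{1,-1}(N_1x)$. Then
$$m(\phi)=M_{w-},\qquad M_{w+}=9r_wM_{w-},\qquad0.999\le M_{w+}+M_{w-}\le1.$$
In the first case $m(\phi)\le1/28$. In the second case $m(\phi)\ge0.999/4>1/5$. ∎

## Appendix A. Auxiliary Facts

### A.1. The cutoff function

Let $\eta$ be a smooth radial probability density supported in $B_M$, with $\eta\le2/|B_M|$. The function $\chi:=\mathbf 1_{B_{M+1}}*\eta$ is smooth, radial, compactly supported and equal to $1$ on $B_1$. By the Cauchy–Schwarz inequality and Plancherel's identity,
$$\|\check\chi\|_{L^1}\le\|\mathbf 1_{B_{M+1}}\|_{L^2}\|\eta\|_{L^2}\le\big(2(1+1/M)^d\big)^{1/2}.$$
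This is at most $2$ for large $M$.

### A.2. Proof of (2.1)

By scaling, $\|\mathcal L_\zeta S_ju\|_\infty\le Ce^{\alpha_0j}\|u\|_\infty$ for $j\le0$. Hence $\mathcal L_\zeta u=\sum_{j\in\mathbb Z}\mathcal L_\zeta\varphi_j(D)u$. By (3.1), the $j$-th term and its first derivatives in $(\zeta,x)$ are bounded by $C(1+|j|)e^{\alpha_0j}\|u\|_\infty$ for $j\le0$, and by $Cje^{-j}\|u\|_{C^4}$ for $j\ge1$. Both bounds are summable.

### A.3. Stationary measures for a dissipative drift

Let $\sigma=\mathbb I$, let $b$ be as in part 3 of Theorem 1.3, and let $\vartheta$ be continuous with values in $[\bar\alpha-\epsilon,\bar\alpha+\epsilon]\subset(1,2)$. Fix $1<p<\bar\alpha-\epsilon$ and put $V(x):=(1+|x|^2)^{p/2}$.

The symmetric second differences of $V$ with step $z$ are bounded by $C\min(|z|^2,|z|^p)$. Therefore $\mathcal A^\vartheta V\le C-cV$, with constants independent of $\vartheta$.

Let $X$ be a solution from the origin, given by (F1). Choose smooth concave nondecreasing functions $f_n$ on $[0,\infty)$ that are eventually constant and satisfy $f_n(0)=0$ and $f_n'\uparrow1$. By concavity, $\mathcal A^\vartheta f_n(V)\le f_n'(V)\mathcal A^\vartheta V$. Applying the martingale property to $f_n(V)$ and letting $n\to\infty$ gives
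$$\frac1T\int_0^T\mathbb EV(X_t)\,dt\le\frac Cc+\frac1{cT}.$$
The time averages therefore have a limit point $\mu$ with $\mu(V)\le C/c$. It satisfies $\mu(\mathcal A^\vartheta u)=0$ for $u\in C_c^\infty$. A cutoff argument and the moment bound extend this to $u\in C_b^\infty$.
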